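\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\s}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
\rule{14cm}{1.5pt}\vspace{.5cm}

{\Large\bf An overdetermined eigenvalue problem on the sphere\\[3mm] with any number of boundary components}

\vspace{.3cm}\rule{14cm}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study positive solutions of $\Delta\xi+\lambda\xi=0$, $0<\lambda\le2$, on domains of $\s^2$ with $k$ boundary components, along which $\xi=0$ and $|\nabla\xi|=1$. For $\lambda=2$ these are the homogeneous solutions of the one-phase problem in $\R^3$. We prove that for every $k\ge2$ the space of solutions is compact and nonempty, and that every symmetric arrangement of holes along the mirrors of a reflection group of rank at least two is realized. Hence there are more than $k/16$ non-congruent one-phase cones with $k$ free boundary components, and at least $ck^2$ if $k$ is even. We also show that for $\lambda=2$ every annular solution is rotationally symmetric, even if $|\nabla\xi|$ takes different values on the two boundary curves.
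\end{abstract}

\section{Introduction}

A domain $\Omega\subset\s^2$ is \emph{of finite type} if it is the complement of $k\geq1$ disjoint closed disks $D_1,\dots,D_k$ with $\mathcal C^2$ boundary. We call these disks the \emph{holes}, and write $\Gamma_i=\partial D_i$. Consider the overdetermined problem
\begin{equation}\label{OEP}
\left\{\begin{array}{cl}
\Delta\xi+\lambda\xi=0,\quad \xi>0&\text{in }\Omega,\\[1mm]
\xi=0,\quad \abs{\nabla\xi}=1&\text{along }\partial\Omega .
\end{array}\right.
\end{equation}
Its solutions $(\Omega,\xi)$ are analytic up to the boundary \cite{KN}. They correspond to the critical domains of the first Dirichlet eigenvalue under an area constraint.

The value $\lambda=2$ has two further meanings. First, $U(x)=|x|\,\xi(x/|x|)$, extended by zero, is a homogeneous solution of the one-phase problem of Alt and Caffarelli \cite{AC},
\[
\Delta U=0\ \text{ in }\{U>0\},\qquad \abs{\nabla U}=1\ \text{ on }\partial\{U>0\}\setminus\{0\}.
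\]
We call $U$ a \emph{one-phase cone}. These cones are the models for isolated singularities of free boundaries in $\R^3$. Second, as used by Souam \cite{Sou}, the map
\begin{equation}\label{X}
X(z)=\nabla\xi(z)+\xi(z)\,z
\end{equation}
is a branched minimal surface with free boundary in the unit ball.

If $k=1$, then $\Omega$ is a geodesic disk \cite{EMaz,Sou}. For $k=2$ and $\lambda=2$, Espinar and Mar\'in \cite{EM} proved rotational symmetry when $\xi$ has infinitely many maximum points. They allowed $\abs{\nabla\xi}$ to be a different constant on each boundary curve. Parise and Zhu \cite{PZ} and, independently, Chodosh and Gianocca \cite{CG} have since proved the critical catenoid conjecture. As a result, the hypothesis on the maximum points is unnecessary when the two constants agree \cite{PZ,Sou2}.

Much less is known for $k\ge3$. Answering a question of Jerison and Kamburov \cite{JK}, Hines, Kolesar and McGrath \cite{HKM} used gluing methods to construct a one-phase cone with $k$ holes for every \emph{sufficiently large} $k$. For embedded free boundary minimal surfaces, by contrast, there is a compactness theorem \cite{FL} and a general existence theory \cite{FS,KKMS}. That theory rests on maximizing the first Steklov eigenvalue. It does not produce the surfaces \eqref{X}, which have branch points when $k\ge3$.

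In this paper we prove compactness and existence theorems for \eqref{OEP}. Let $G\subset O(3)$ be a finite group generated by reflections and containing at least two of them. Let $P\subset\s^2$ be a $G$-invariant set of $k\ge2$ points. Denote by $\mathcal P$ the connected component of the inclusion in the space of $G$-equivariant injections $P\to\s^2$. The holes of a solution are convex (Lemma \ref{convex}), and the \emph{center} of a hole $D$ is the direction of $\int_Dx\,dA$. A $G$-invariant solution has \emph{type $(G,P)$} if its centers form an element of $\mathcal P$.

\begin{quote}
\textbf{Theorem A}: {\it Suppose that at most one orbit of $P$ lies outside the mirrors of $G$. Then, for every $\lambda\in(0,2]$, problem \eqref{OEP} has a solution of type $(G,P)$.}
\end{quote}

So any numbers of holes can be placed on the edges of a chamber of $G$, and holes can be placed at any of its vertices. For example, there are solutions with $k$ holes equally spaced on a great circle, for every $k\geq2$, and solutions with holes at the vertices of each Platonic solid.

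\begin{quote}
\textbf{Corollary B}: {\it For every $k\ge3$ there are more than $k/16$ pairwise non-congruent one-phase cones in $\R^3$ with exactly $k$ holes. If $k$ is even there are at least $ck^2$, where $c>0$ is an absolute constant.}
\end{quote}

The main step is an analogue of the theorem of Fraser and Li \cite{FL}. It requires no symmetry.

\begin{quote}
\textbf{Theorem C}: {\it For every $k\ge2$ and $\lambda_0>0$, the set of solutions to \eqref{OEP} with $k$ holes and $\lambda\in[\lambda_0,2]$ is compact in the smooth topology.}
\end{quote}

Finally, we remove the hypothesis on the maximum points from the theorem of Espinar and Mar\'in in its full generality.

\begin{quote}
\textbf{Theorem D}: {\it Let $\Omega\subset\s^2$ be an annulus with $\mathcal C^2$ boundary, and let $\xi>0$ solve $\Delta\xi+2\xi=0$ in $\Omega$. Suppose that $\xi=0$ and $\abs{\nabla\xi}=b_i>0$ along $\Gamma_i$, $i=1,2$. Then $\Omega$ and $\xi$ are rotationally symmetric.}
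\end{quote}

\begin{remark}
Theorem A is proved by degree theory and says nothing about uniqueness. In particular, we do not classify the solutions with three holes. Theorem C needs the Neumann constants to be equal, since the rotational solutions of \cite{EM} degenerate as $b_1/b_2\to0$.
\end{remark}

\begin{remark}
Combining compactness with a mod $2$ degree follows the approach of White \cite{Wh} to minimal surfaces. Extremal domains that are complements of small balls were constructed by Sicbaldi \cite{Sic}. The types in Theorem A and the count in Corollary B are modeled on \cite{KKMS}. The proof of Theorem D adapts arguments of \cite{CG} and \cite{FS} to two different radii.
\end{remark}

\subsection{Organization of the paper}

In Section \ref{s2} we show that the holes are convex and derive two balancing identities. Section \ref{s3} proves Theorem C. Convexity leaves only one possible degeneration, to a pair of hemispheres, and we exclude it with the Faber--Krahn inequality. In Section \ref{s4} we show that, as $\lambda\to0$, the holes become round, equal and separated. In Section \ref{s5} we compute the degree in this regime, in terms of the logarithmic energy of the centers, and deduce Theorem A and Corollary B. Section \ref{s6} proves Theorem D and its consequence for minimal annuli.

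\section{Convexity and balancing}\label{s2}

Throughout, $k\ge2$ and $0<\lambda\le2$. Along $\Gamma_i$, we denote by $n$ the unit normal pointing into $\Omega$ and set $\nu=-n$. The geodesic curvature $\kappa$ has the sign that is positive for convex holes.

\subsection{The $P$-function}

The following function is used in \cite{EM} for $\lambda=2$.

\begin{lemma}\label{convex}
A solution to \eqref{OEP} satisfies $\abs{\nabla\xi}\le1$ and $\kappa>0$. In particular, each hole is strictly convex and lies in an open hemisphere.
\end{lemma}

\begin{proof}
Let $W=\abs{\nabla\xi}^2+\frac\lambda2\xi^2$. Bochner's formula gives
\[
\tfrac12\Delta W=\abs{\nabla^2\xi+\tfrac\lambda2\xi\,g}^2+(1-\tfrac\lambda2)\abs{\nabla\xi}^2\ge0 .
\]
If $W$ were constant, $\nabla^2\xi$ would be pure trace. Then $\xi$ would be the restriction of an affine function, and $\Omega$ would be a disk. So $W<1$ in $\Omega$, and the Hopf lemma gives $0<\partial_\nu W=2\kappa$.
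\end{proof}

We extend $\xi$ by zero to the holes. It is then $1$-Lipschitz, and
\begin{equation}\label{measure}
\Delta\xi+\lambda\xi=\mu\quad\text{on }\s^2,
\end{equation}
where $\mu$ is the length measure of $\partial\Omega$.

\subsection{Balancing identities}

For $0<\lambda<2$, the Green function of $\Delta+\lambda$ on $\s^2$ has the form
\begin{equation}\label{green}
\mathcal G_\lambda(x,y)=c_\lambda+\frac1{2\pi}\log|x-y|+\mathcal R_\lambda(x,y).
\end{equation}
Here $c_\lambda$ is a constant, $|x-y|$ is the distance in $\R^3$, and $\mathcal R_\lambda=O(\lambda)$ in $\mathcal C^1$ as $\lambda\to0$. The remainder is smooth off the diagonal, where its leading singularity is a multiple of $|x-y|^2\log|x-y|$.

\begin{lemma}\label{force}
Let $\Omega$ be a $\mathcal C^{2,\alpha}$ domain of finite type whose first Dirichlet eigenvalue $\lambda$ is less than $2$. Let $u>0$ be a first eigenfunction and set $\mu=\abs{\nabla u}ds$. If $A$ is a union of holes and $K$ is a Killing field, then
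\begin{equation}\label{forceeq}
\int_{\partial A}\abs{\nabla u}^2\ip Kn\,ds=2\int_{\partial A}\int_{\partial\Omega\setminus\partial A}\ip{K(x)}{\nabla_x\mathcal G_\lambda(x,y)}\,d\mu(y)\,d\mu(x).
\end{equation}
Both sides vanish for a solution to \eqref{OEP}.
\end{lemma}

\begin{proof}
The extension of $u$ by zero is the single layer potential $\int\mathcal G_\lambda(\cdot,y)\,d\mu(y)$. On $\partial\Omega$, the principal value of its gradient is the mean of the two one-sided limits, which is $\frac12\abs{\nabla u}n$. Pair this with $K$ and integrate over $\partial A$ against $\mu$. The part with $x,y\in\partial A$ cancels: since $\mathcal G_\lambda$ is symmetric and rotation invariant, that part of the integrand is antisymmetric. The last assertion holds because $K$ is divergence free.
\end{proof}

The next fact is a special case of the classification in \cite{Tr}.

\begin{lemma}\label{planar}
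Let $\xi>0$ be harmonic outside finitely many disjoint compact smooth disks $K_i\subset\R^2$, with $\xi=0$ and $\abs{\nabla\xi}=1$ on their boundaries. Then there is only one disk, and it is round.
\end{lemma}

\begin{proof}
Let $\ell=\sum\abs{\partial K_i}$. By positivity, $\xi=\frac{\ell}{2\pi}\log|x|+c+O(|x|^{-1})$ at infinity. Integrating the divergence-free field $\abs{\nabla\xi}^2x-2\ip x{\nabla\xi}\nabla\xi$ gives $4\pi\sum\abs{K_i}=\ell^2$. By the isoperimetric inequality the left side is at most $\sum\abs{\partial K_i}^2$, and the claim follows.
\end{proof}

\section{Compactness}\label{s3}

Let $(\Omega_j,\xi_j)$ be solutions with $k$ holes $D^j_i$ and with $\lambda_j\to\lambda\in[0,2]$. We pass to subsequences without comment.

\subsection{Limits of solutions}

We consider two kinds of limits. One is the limit on $\s^2$. The other is the limit on $\R^2$ obtained by magnifying both the distance and $\xi_j$ by a factor $r_j^{-1}\to\infty$, about a point of a hole.

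In both cases the functions converge locally uniformly to a $1$-Lipschitz function $\xi\ge0$. The holes converge to closed convex sets $K_i$, on which $\xi$ vanishes; in $\R^2$ some of them may be empty. By the continuity of the length measures of convex curves, \eqref{measure} passes to the limit, with $\lambda=0$ in $\R^2$. The limit measure is $\mu=\sum\mu_i$, where $\mu_i$ is
\begin{itemize}
\item the length measure of $\partial K_i$, if $K_i$ has interior;
\item twice the length measure of $K_i$, if $K_i$ is one-dimensional;
\item zero, if $K_i$ is a point.
\end{itemize}

We will use De Silva's flatness theorem \cite{DS}. It provides a universal $\epsilon>0$ with the following property. Let $v\geq0$ solve $\Delta v=f$ in $\{v>0\}\cap B_1$, with $\abs{\nabla v}=h$ on the free boundary, which passes through the origin. Suppose that
\[
(x_2-\epsilon)^+\le v\le(x_2+\epsilon)^+,\qquad \|f\|_{L^\infty}\le\epsilon,\qquad\|h-1\|_{\mathcal C^{1}}\le\epsilon .
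\]
Then the free boundary in $B_{1/2}$ is a single $\mathcal C^{1,\alpha}$ graph, with uniform bounds. We apply this in isothermal coordinates. Bounds of all orders then follow from the hodograph transformation \cite{KN}.

\begin{lemma}\label{limit}
For a limit of either kind, the following hold.
\begin{itemize}
\item[(i)] If some $K_i$ is one-dimensional, then it lies in a complete geodesic $L$ which is a union of one-dimensional limit holes. Moreover, $\xi$ has normal derivative $1$ on both sides of $L$.
\item[(ii)] Suppose that every $K_i$ is compact, that none is one-dimensional, and that at least one has interior. Then the nonempty $K_i$ are disjoint smooth disks, and the convergence is smooth.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x$ be a boundary point of a limit hole which is not a point, and blow up $\xi$ at $x$. The limit holes through $x$ converge to their tangent cones. The complement of these cones is a finite union of sectors. On each sector, a blow-up $\xi_\infty$ is harmonic and nonnegative and vanishes on the sides.

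If the sector has angle $\theta$, such a function is a multiple of $r^{\pi/\theta}\sin(\pi\varphi/\theta)$. Since $\xi_\infty$ is $1$-Lipschitz, it vanishes unless $\theta=\pi$, and in that case its slope is at most $1$. So the density of $\Delta\xi_\infty$ on a ray is at most the number of half-plane sectors adjacent to that ray.

On the other hand, each limit hole through $x$ that is not a point contributes density $1$ to each of its two boundary rays. If its tangent cone is a ray or a line, it contributes density $2$ there. Only two possibilities remain.
\begin{itemize}
\item[(a)] There is one half-plane sector. Exactly one limit hole through $x$ is not a point, its tangent cone is the opposite half-plane, and $\xi_\infty=x_2^+$ in suitable coordinates.
\item[(b)] There are two half-plane sectors. The tangent cones are one line or two opposite rays, and $\xi_\infty=|x_2|$.
\end{itemize}

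A convex set whose tangent cone is one-dimensional is itself one-dimensional. So (b) holds at every point of a one-dimensional limit hole. The union of these holes is therefore closed, and is locally a geodesic without endpoints. This proves (i).

In the situation of (ii), alternative (a) holds at every such $x$. So the limit holes with interior are disjoint closed disks. Fix $x\in\partial K_i$ and a small ball about $x$. For large $j$, the function $\xi_j$ is $\epsilon$-flat in this ball: the lower bound comes from uniform convergence, and the upper bound also uses that $D_i^j$ contains any given compact subset of the interior of $K_i$. Hence $\partial\Omega_j$ is a single smooth graph near $x$, with uniform estimates.

It follows that no other hole accumulates on $K_i$. The complement of the disks $K_i$ is connected and $\xi\not\equiv0$, so $\xi>0$ there by the strong maximum principle. Thus no limit hole is a point.
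\end{proof}

\subsection{Proof of Theorem C}

Suppose $\lambda_j\geq\lambda_0$, and take the limit on $\s^2$. The holes cannot all converge to points. Indeed, points have zero capacity, so this would force $\lambda_j\to0$. By Lemma \ref{limit}(ii), it suffices to exclude one-dimensional limit holes.

Assume that there is one, and take $L$ to be the equator $\{x_3=0\}$. Each of the two hemispheres contains a component of $\{\xi>0\}$, whose first Dirichlet eigenvalue is $\lambda\le2$. A hemisphere has eigenvalue $2$. Hence $\lambda=2$ and $\xi=|x_3|$. All the holes converge into $L$, and their limits cover $L$.

By a \emph{$\delta$-chain} we mean a closed curve near $L$, with nonzero winding number about the $x_3$-axis, which consists of finitely many arcs inside holes and geodesic segments of length at most $\delta$. We call these segments \emph{links}. Suppose that a chain visits some hole twice. We can split it inside that hole into two closed curves, one of which still has nonzero winding number. So we may always assume that a chain has at most $k$ links.

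Let $g_j$ be the infimum of those $\delta$ for which $\Omega_j$ has a $\delta$-chain. Then $g_j>0$, because the holes are disjoint and convex. Also $g_j\to0$, because their limits cover $L$.

\begin{quote}
{\bf Claim A:} {\it The total area of the holes is at most $Cg_j^2$.}
\end{quote}

\begin{proof}[Proof of Claim A]
Let $Z$ be the union of the links of a $2g_j$-chain. The two poles lie in different components $\Omega^\pm$ of $\Omega_j\setminus Z$. Put $\chi=\min\{1,\operatorname{dist}(\cdot,Z)/g_j\}$. The set where $\nabla\chi\neq0$ has area $O(g_j^2)$, and $\xi_j=O(g_j)$ on it. Therefore
\[
\int_{\Omega^\pm}\abs{\nabla(\chi\xi_j)}^2-\lambda_j\int_{\Omega^\pm}(\chi\xi_j)^2=\int_{\Omega^\pm}\xi_j^2\abs{\nabla\chi}^2\le Cg_j^2 .
\]
Since $\xi_j\to|x_3|$, the norms $\|\chi\xi_j\|_{L^2(\Omega^\pm)}$ are bounded below. So the first Dirichlet eigenvalue of $\Omega^\pm$ is at most $2+Cg_j^2$.

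By the Faber--Krahn inequality on $\s^2$, this eigenvalue is at least that of a cap of the same area. The eigenvalue of a cap is a decreasing function of its area, with nonzero derivative at the hemisphere. Hence $\abs{\Omega^\pm}\ge2\pi-Cg_j^2$. The holes are disjoint from $\Omega^+\cup\Omega^-$, and the claim follows.
\end{proof}

Call a hole \emph{long} if its diameter divided by $g_j$ tends to infinity. Magnify by $g_j^{-1}$ about any point of a long hole. Its limit is convex and unbounded, and has finite area by Claim A. So the limit is one-dimensional, and Lemma \ref{limit}(i) applies.

We now construct a chain with links of length $o(g_j)$. Call a long hole \emph{horizontal} if it contains a geodesic segment of length $\gg g_j$ whose direction is asymptotically tangent to $L$. Any hole whose diameter is bounded below is horizontal, so horizontal holes exist.

Let $D$ be a horizontal hole and let $p$ be its easternmost point. Let $q$ be the western end of a segment as above. The segment from $q$ to $p$ lies in $D$ and has length $\gg g_j$. All blow-ups of $D$ at scale $g_j$ are one-dimensional, so this segment has the same limiting direction at $q$ as the given one. It is therefore asymptotically tangent to $L$ along its whole length.

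Magnify by $g_j^{-1}$ about $p$. The limit of $D$ is the ray pointing west. By Lemma \ref{limit}(i), the opposite ray is covered by finitely many limit holes, and one of them is unbounded to the east. That one is the limit of a horizontal long hole $D'$. So $p$ can be joined to a point of $D'$, at distance $O(g_j)$, by arcs inside holes and links of length $o(g_j)$. Continue inside $D'$ to its easternmost point. In this step the longitude increases by an amount $\gg g_j$.

After at most $k$ steps some hole repeats. We obtain a closed curve along which the longitude increases by a positive total amount, and this curve is an $o(g_j)$-chain. This contradicts the definition of $g_j$ and proves Theorem C. \qed

\section{Solutions with small eigenvalue}\label{s4}

Let $m=\sum\abs{D_i}$ be the total area of the holes. Define $\varepsilon>0$ by $m=k\pi\varepsilon^2$.

\begin{proposition}\label{small}
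Let $(\Omega_j,\xi_j)$ be solutions with $k$ holes and $\lambda_j\to0$. Then, along a subsequence, the holes converge to $k$ distinct points. After magnification by $\varepsilon_j^{-1}$ about its center, each hole converges smoothly to the unit disk.
\end{proposition}

\begin{proof}
The limit of $\xi_j$ on $\s^2$ is subharmonic, hence constant. So $\mu=0$ and every hole converges to a point. We drop the index $j$, and write $\ell_i=\abs{\Gamma_i}$ and $\ell=\max\ell_i$.

By \eqref{measure} and \eqref{green}, the function $\sum V_i$ is constant on $\partial\Omega$ up to an error $O(\ell)$, where
\[
V_i(x)=\int_{\Gamma_i}\log\frac1{|x-y|}\,ds(y).
\]
A convex curve has length at most $Cr$ in any ball of radius $r$. Hence
\begin{equation}\label{pot}
-C\ell_i\le V_i\le\ell_i\log\frac1{\ell_i}+C\ell_i\ \text{ on }\s^2,\qquad V_i\ge\ell_i\log\frac1{\ell_i}\ \text{ on }\Gamma_i .
\end{equation}

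Let $A$ be the union of the holes that converge to a given point. Let $\delta$ be its diameter and $\ell_A$ its perimeter. Comparing $\sum V_i$ on $\partial A$ and on the longest boundary curve gives
\[
\sum_{D_i\subset A}\ell_i\log\frac1{\ell_i}\ge\ell\log\frac1\ell-C\ell,\qquad\text{so that}\qquad\ell_A\ge c\,\ell .
\]

Now magnify by $\delta^{-1}$ about a point of $A$. The holes in $A$ have compact limits, and the other holes disappear. By Lemma \ref{limit}(i), no limit hole is one-dimensional.

Suppose that all the limit holes are points. These form a set $Q\subset\R^2$ of diameter one. For $q\in Q$, let $\tau_q\ge0$ be the limiting fraction of $\ell_A$ carried by the holes converging to $q$, so that $\sum\tau_q=1$.

Fix $p\in Q$. Apply Lemma \ref{force} to the union $B$ of the holes converging to $p$, and divide by $\abs{\partial B}\,\ell_A/\delta$. The holes outside $A$ and the remainder $\mathcal R_\lambda$ contribute $O(\delta\ell/\ell_A)$, which tends to zero. In the limit,
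\begin{equation}\label{bal}
\sum_{q\in Q\setminus\{p\}}\tau_q\,\frac{p-q}{|p-q|^2}=0\qquad\text{for every }p\in Q .
\end{equation}
The convex hull of $Q$ has at least two vertices, so it has a vertex $p$ with $\tau_p<1$. At that vertex \eqref{bal} fails.

So some limit hole has interior. By Lemmas \ref{limit}(ii) and \ref{planar}, $A$ is a single hole, and it converges smoothly to a round disk. In particular, the $k$ holes converge to distinct points.

Finally, \eqref{pot} now shows that the numbers $\ell_i\log(1/\ell_i)$ agree up to $O(\ell)$. Hence $\ell_i/\ell\to1$ for all $i$.
\end{proof}

\section{Overdetermined solutions of prescribed type}\label{s5}

Fix $(G,P)$ as in Theorem A. As $p$ ranges over $\mathcal P$, the points at vertices of a chamber stay fixed. The points on each open edge keep their order, and the point in the open chamber, if there is one, moves freely. So $\mathcal P$ is an open cell.

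A sequence leaves every compact subset of $\mathcal P$ only if two of the $k$ points collide. Indeed, a point that approaches a mirror on which it does not lie also approaches its own reflection. Thus the logarithmic energy
\[
\mathcal E(p)=-\sum_{i<l}\log|p_i-p_l|
\]
is proper and bounded below on $\mathcal P$.

By symmetry, the critical points of $\mathcal E$ on $\mathcal P$ are critical among all configurations. They form a compact set, since magnifying a collision would give a solution of \eqref{bal} with positive weights. So every sufficiently large sublevel set $\mathcal P_0=\{\mathcal E\le c\}$ is a compact deformation retract of $\mathcal P$. By the Poincar\'e--Hopf theorem,
\begin{equation}\label{PH}
\deg(\nabla\mathcal E,\mathcal P_0)=\chi(\mathcal P_0)=1 .
\end{equation}
If $\mathcal P$ is a single point, this degree is $1$ by convention.

\subsection{The Fredholm map}

In polar coordinates about its center $p_i$, a convex hole has the form $\{r\le\rho_i(\theta)\}$. The centering condition says exactly that
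\[
\eta_i(\theta)=\int_0^{\rho_i(\theta)}\sin^2t\,dt
\]
has no first Fourier modes. Choose equivariant frames at the $p_i$ that depend smoothly on $p\in\mathcal P$.

The pairs $(p,\eta)$ then parametrize the $G$-invariant families of disjoint $\mathcal C^{2,\alpha}$ holes with $\kappa>0$ and centers in $\mathcal P$. They form an open subset $\mathcal U$ of the product of $\mathcal P$ with a Banach space. Let $\lambda_1(p,\eta)$ and $u>0$ be the first Dirichlet eigenvalue and eigenfunction of the complement of the holes. Define
\[
\mathcal F(p,\eta)=\bigl(\log\abs{\nabla u}\big|_{\Gamma_i}\bigr)_{i=1}^k .
\]
We regard $\mathcal F(p,\eta)$ as a $G$-invariant $k$-tuple of $\mathcal C^{1,\alpha}$ functions of $\theta$, modulo a common constant. Both $\lambda_1$ and $\mathcal F$ are smooth, as one sees by transplanting to a fixed domain. The zeros of $\mathcal F$ with $\lambda_1\le2$ are exactly the solutions to \eqref{OEP} of type $(G,P)$ with $\lambda\le2$.

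At a zero the boundary is smooth. By Hadamard's formula, the variation of $\log\abs{\nabla u}$ under a normal displacement $\phi$ is then $\Lambda\phi$ plus lower order terms, where $\Lambda$ is the harmonic Dirichlet-to-Neumann operator. This operator has index zero from $\mathcal C^{2,\alpha}$ to $\mathcal C^{1,\alpha}$. The $G$-invariant first Fourier modes, which we removed from $\eta$, form a space of dimension $\dim\mathcal P$. Since we also divide by the constants, $\mathcal F$ is Fredholm of index one near its zero set.

We use Smale's mod $2$ degree \cite{Sm}. For a smooth Fredholm map of index zero with compact zero set, it is the parity of the number of preimages, near that set, of a small regular value. It vanishes if the map is the restriction to the boundary of a map of index one with compact zero set. It agrees mod $2$ with the Brouwer degree of any Lyapunov--Schmidt reduction.

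\subsection{The degree for small holes}

\begin{proposition}\label{degree}
Fix $\lambda_*\in(0,2]$. If $\varepsilon$ is small, the restriction of $\mathcal F$ to $\{m=k\pi\varepsilon^2,\ \lambda_1<\lambda_*\}$ has compact zero set and degree $1$ mod $2$.
\end{proposition}

\begin{proof}
Write $\eta_i=\varepsilon^3(\frac13+\zeta_i)$, so that $\rho_i=\varepsilon(1+\zeta_i)$ to first order in $\zeta_i$ and to leading order in $\varepsilon$. By Theorem C, the eigenvalues of the zeros in question tend to $0$ with $\varepsilon$. By Proposition \ref{small}, these zeros have $\zeta\to0$ in $\mathcal C^{2,\alpha}$, and $p$ lies in the interior of a fixed large sublevel set $\mathcal P_0$.

So it suffices to work in the region where $p\in\mathcal P_0$ and $\|\zeta\|_{\mathcal C^{2,\alpha}}$ is less than a small fixed number. In this region $\lambda_1\to0$ uniformly as $\varepsilon\to0$.

Let $\mathcal F_0(\zeta)_i$ be the logarithm of the density, with respect to arclength, of the equilibrium measure of the planar curve $r=(1+3\zeta_i)^{1/3}$.

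\begin{quote}
{\bf Claim A:} {\it As $\varepsilon\to0$, $\mathcal F\to\mathcal F_0$ together with its first derivative in $\zeta$, uniformly in this region. The fluxes $F_i=\int_{\Gamma_i}\abs{\nabla u}$ are asymptotically equal.}
\end{quote}

\begin{proof}[Proof of Claim A]
Normalize $\mu=\abs{\nabla u}ds$ to have total mass $k$, and write it as $f_i(\theta)\,d\theta$ on $\Gamma_i$. By \eqref{green}, the condition $u=0$ says that
\[
\int\bigl(\log|x-y|+2\pi\mathcal R_{\lambda_1}(x,y)\bigr)\,d\mu(y)
\]
takes one constant value on all of $\partial\Omega$. On $\Gamma_i$, this function equals
\[
F_i\log\varepsilon+S_{\zeta_i}f_i+a_i+O(\varepsilon).
\]
Here $S_{\zeta_i}:\mathcal C^{1,\alpha}\to\mathcal C^{2,\alpha}$ is the logarithmic single layer operator of the planar curve, and $a_i$ is a bounded constant.

Separate the mean values on the curves $\Gamma_i$ from the oscillating parts, and divide the mean values by $\log\varepsilon$. The resulting linear system for $f$ differs by $o(1)$, in operator norm, from the system
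\[
S_{\zeta_i}f_i=\text{constant on }\Gamma_i,\qquad F_1=\dots=F_k=1 .
\]
The same is true of the derivatives of the two systems in $\zeta$. Indeed, the parametrized kernels depend smoothly on $\zeta$ and $\lambda_1$, and the derivative of $\lambda_1$ in $\zeta$ is bounded by Hadamard's formula.

The limit system is invertible, and its solution is the $k$-tuple of equilibrium measures. So $f$ converges to that solution, together with its derivative in $\zeta$. The factor $\varepsilon^{-1}$ in $\abs{\nabla u}$ only adds a common constant to $\mathcal F$.
\end{proof}

The derivative of $\mathcal F_0$ at $\zeta=0$ multiplies the $n$-th Fourier mode by $|n|-1$. Let $\Pi$ be the projection that deletes the first modes. Then the system
\[
\Pi\mathcal F=0,\qquad m/\varepsilon^2=k\pi
\]
converges in $\mathcal C^1$ to a system whose derivative at $\zeta=0$ is invertible. So for each $p\in\mathcal P_0$ it has a unique small solution $\zeta(p)$. This solution is smooth in $p$ and tends to $0$ uniformly as $\varepsilon\to0$. For the corresponding domain,
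\[
\log\abs{\nabla u}=c+\ip{b_i(p)}{e^{\mathrm i\theta}}\quad\text{on }\Gamma_i,\qquad b_i(p)\in T_{p_i}\s^2,
\]
and $b_i\to0$. The reduced map is the vector field $b=(b_i)$ on $\mathcal P_0$.

To compute $b$, apply \eqref{forceeq} to the hole $D_i$, with $K$ a rotation about an axis orthogonal to $p_i$. We have $e^c\sim1/(2\pi\varepsilon)$ and $\int_{\Gamma_i}\ip Kn\,ds=0$. So the left side of \eqref{forceeq} is
\[
e^{2c}\int_{\Gamma_i}\bigl(e^{2\ip{b_i}{e^{\mathrm i\theta}}}-1\bigr)\ip Kn\,ds=\frac{\ip{b_i}{K(p_i)}+o(|b_i|)}{2\pi\varepsilon}.
\]
By \eqref{green}, the right side is $-\frac1\pi\ip{\nabla_{p_i}\mathcal E}{K(p_i)}+o(1)$. Hence
\[
b/\varepsilon\longrightarrow-2\nabla\mathcal E\quad\text{uniformly on }\mathcal P_0 .
\]
By \eqref{PH}, $b$ has degree $\pm1$ on $\mathcal P_0$.
\end{proof}

\subsection{Proofs of Theorem A and Corollary B}

\begin{proof}[Proof of Theorem A]
Suppose that there is no solution of type $(G,P)$ with eigenvalue $\lambda_*\in(0,2]$. Take $\varepsilon$ as in Proposition \ref{degree} and consider
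\[
\mathcal Z=\{\mathcal F=0,\ \lambda_1\le\lambda_*,\ m\ge k\pi\varepsilon^2\}.
\]
By Proposition \ref{small}, $\lambda_1$ is bounded away from zero on $\mathcal Z$. So by Theorem C, every sequence in $\mathcal Z$ has a subsequence converging smoothly to a solution with $k$ holes. This limit is $G$-invariant and its centers are distinct. Its holes are strictly convex by Lemma \ref{convex}. It therefore belongs to $\mathcal U$, and $\mathcal Z$ is compact.

By assumption, $\mathcal Z$ lies in $\{\lambda_1<\lambda_*\}$. Thus $\mathcal F$ has compact zero set on the manifold with boundary $\{\lambda_1<\lambda_*,\ m\ge k\pi\varepsilon^2\}$. Its restriction to the boundary then has degree zero. This contradicts Proposition \ref{degree}.
\end{proof}

\begin{proof}[Proof of Corollary B]
Let $G$ be generated by two reflections $\tau_1,\tau_2$ in orthogonal planes. Write $k=v+2(n_1+n_2)$ with $v\in\{0,1\}$. Let $P$ consist of $v$ points fixed by $G$, together with $n_a$ orbits of two points on the mirror of $\tau_a$, for $a=1,2$. Theorem A with $\lambda=2$ gives a cone in which $\tau_a$ preserves exactly $v+2n_a$ holes. There are $\lfloor k/4\rfloor+1$ choices of the unordered pair $\{n_1,n_2\}$.

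Since $k\ge3$, the symmetry group of each cone is finite. Its reflections generate a Coxeter group of rank at most three. Every pair of reflections in orthogonal planes is conjugate into the stabilizer of a vertex of the chamber. A dihedral stabilizer of order $2l$ contains no conjugacy class of such pairs if $l$ is odd, one if $l\equiv2$ mod $4$, and two if $4$ divides $l$. The chambers of rank three have angles $(\pi/2,\pi/2,\pi/l)$, or $(\pi/2,\pi/3,\pi/l)$ with $l\le5$. So there are at most four classes in all. Each cone therefore accounts for at most four choices of $\{n_1,n_2\}$, and we obtain more than $k/16$ cones.

If $k$ is even, use three mutually orthogonal mirrors and write $k=2v+4(n_1+n_2+n_3)$ with $v\in\{0,1\}$. Place $v$ orbits at a vertex and $n_a$ orbits on the $a$-th mirror. The numbers of holes preserved by the three reflections take at least $c'k^2$ values as an unordered triple. Two of the mirrors determine the third, so again each cone accounts for at most four of these values.
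\end{proof}

\section{Annular solutions and a geometric application}\label{s6}

\begin{proof}[Proof of Theorem D]
Identify $\overline\Omega$ conformally with a cylinder $[0,T]\times\s^1$, with coordinates $(t,\varphi)$. Let $X$ be given by \eqref{X}. Then $dX=\nabla^2\xi+\xi g$ is a trace-free Codazzi tensor, and $X$ is harmonic and weakly conformal, with unit normal $z$. Along $\Gamma_i$,
\begin{equation}\label{robin}
X=b_in,\qquad\partial_\nu X=\kappa X,
\end{equation}
and the tangent to $\Gamma_i$ is an eigenvector of $dX$ with eigenvalue $b_i\kappa$.

So the Hopf differential is real along the boundary, and hence is a constant multiple of $(dt+\mathrm i\,d\varphi)^2$. The constant is not zero, since $\xi$ is not linear. Thus $X$ is an immersion, and $\kappa$ has the same strict sign on both boundary curves. Applying the Hopf lemma to the subharmonic function $|X|^2$, on a curve where it attains its maximum, gives $\kappa>0$.

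Consider the quadratic form
\[
q(f)=\int_\Omega\abs{\nabla f}^2-\int_{\partial\Omega}\kappa f^2 .
\]
By \eqref{robin}, the components $X^1,X^2,X^3$ lie in its kernel. They are linearly independent because the normal $z$ is not constant.

\begin{quote}
{\bf Claim A:} {\it The form $q$ has index one, and its kernel is spanned by $X^1,X^2,X^3$.}
\end{quote}

\begin{proof}[Proof of Claim A]
The idea of writing $q$ in terms of a radial factor and a divergence-free tensor is due to Chodosh and Gianocca \cite{CG}.

Put $R=|X|>0$ and $\Theta=X/R$. The Jacobian of $\Theta$ is $\xi\det(dX)/R^3$. So $\Theta$ is a local diffeomorphism in $\Omega$ and has a fold along $\partial\Omega$. It maps $\Gamma_i$ bijectively to its dual convex curve. Attach to each $\Gamma_i$ the disk bounded by that curve on the side which $\Theta$ does not locally cover. This gives a local homeomorphism between two spheres, so $\Theta$ is injective.

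It follows that the functions $R\cdot(F\circ\Theta)$, with $F\in\mathcal C^\infty(\s^2)$, are dense in $H^1(\Omega)$. Indeed, they include all smooth functions whose quotient by $R$ is, near the boundary, independent of the transverse fold coordinate.

Since $\Delta R=R\abs{\nabla\Theta}^2$ and $\partial_\nu R=\kappa R$, integration by parts gives
\[
q\bigl(R\cdot(F\circ\Theta)\bigr)=B(F,F):=\int_{\s^2}S(\nabla F,\nabla F)-F^2\operatorname{tr}S .
\]
Here $S\ge0$ is the push-forward by $\Theta$ of the tensor measure $R^2g^{-1}dA$. Linear functions lie in the kernel of $B$, which says that $\operatorname{div}S=0$.

If $S$ is smooth, divergence free and positive definite, then it is the cofactor tensor of $\nabla^2h+hg$, where $h$ is the support function of a convex body $\mathcal K$. In that case $B(F,F)=-6V(\mathcal K,F,F)$ is a mixed volume. Minkowski's inequality \cite[Chapter 7]{Sch} then states that
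\[
B(F,1)^2\ge B(F,F)\,B(1,1).
\]
For our $S$, the same inequality follows by averaging over small rotations, adding a small multiple of $g$, and passing to the limit. As $B(1,1)<0$, the index is one.

If the kernel had dimension at least four, some nonzero element would vanish to second order at an interior point. Since $\Omega$ is planar, that element would have at least three nodal domains. This contradicts Courant's theorem.
\end{proof}

We finish as in \cite[Section 6]{FS}. Let $\mathcal V$ be the space of $V\in H^1(\Omega,\R^3)$ with $\ip VX=0$ on $\partial\Omega$. On $\mathcal V$, the second variation of energy is $Q(V)=\sum_aq(V^a)$. Set $M(V)=\int_{\partial\Omega}\kappa V\in\R^3$. By Claim A, $M(V)=0$ implies $Q(V)\ge0$, with equality only if $V=AX$ for a constant matrix $A$.

The second variation of area in the direction $fz$ is $q(f)-2\int_\Omega f^2$. This is negative definite on the four-dimensional span of $1,X^1,X^2,X^3$. We use two facts from \cite[Section 6]{FS}, whose proofs do not depend on the radii of the boundary spheres.
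\begin{itemize}
\item On an annulus, if $f$ satisfies one linear condition, then $fz$ can be completed to a conformal variation by adding a tangent field that is tangent to the boundary.
\item For conformal variations, the second variations of area and energy agree.
\end{itemize}
So $Q$ is negative definite on a three-dimensional space $\mathcal N\subset\mathcal V$. The map $M$ is injective on $\mathcal N$, hence maps it onto $\R^3$.

Differentiating \eqref{robin} in the coordinate $\varphi$ shows that $X_\varphi$ lies in $\mathcal V$ and in the kernel of $Q|_{\mathcal V}$. Choose $Y\in\mathcal N$ with $M(X_\varphi-Y)=0$. Then
\[
0\le Q(X_\varphi-Y)=Q(Y),
\]
so $Y=0$ and $X_\varphi=AX$.

Since $X$ is periodic in $\varphi$ and its image spans $\R^3$, we have $e^{2\pi A}=I$. Hence the orbit $X(\Gamma_1)$ is a planar curve. It also lies on a sphere, so it is a circle, and so is its dual curve $\Gamma_1$. The Cauchy data of $\xi$ on $\Gamma_1$ are therefore rotationally symmetric. The theorem follows by unique continuation.
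\end{proof}

In \cite[Section 6]{EM}, Espinar and Mar\'in consider embedded minimal annuli in the unit ball whose two boundary curves meet concentric spheres orthogonally from the inside. Their Claims A--D show that the Gauss map of such an annulus is injective and that its support function is positive. These claims do not use the hypothesis on critical points. The support function then satisfies the assumptions of Theorem D, with $b_1$ and $b_2$ the radii of the two spheres. Consequently, \emph{every such annulus is a rotationally symmetric piece of a catenoid}. For $b_1=b_2$ this is the theorem of \cite{CG,PZ}.

\begin{thebibliography}{99}

\bibitem{AC} H. W. Alt, L. A. Caffarelli, Existence and regularity for a minimum problem with free boundary, J. Reine Angew. Math. 325 (1981).

\bibitem{CG} O. Chodosh, M. Gianocca, preprint (2026); see the account in the introduction of \cite{PZ}.

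\bibitem{DS} D. De Silva, Free boundary regularity for a problem with right hand side, Interfaces Free Bound. 13 (2011).

\bibitem{EM} J. M. Espinar, D. A. Mar\'in, An overdetermined eigenvalue problem and the Critical Catenoid conjecture, arXiv:2310.06705.

\bibitem{EMaz} J. M. Espinar, L. Mazet, Characterization of $f$-extremal disks, J. Differential Equations 266 (2019).

\bibitem{FL} A. Fraser, M. Li, Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary, J. Differential Geom. 96 (2014).

\bibitem{FS} A. Fraser, R. Schoen, Sharp eigenvalue bounds and minimal surfaces in the ball, Invent. Math. 203 (2016).

\bibitem{HKM} C. Hines, J. Kolesar, P. McGrath, New homogeneous solutions for the one-phase free boundary problem, preprint (2025).

\bibitem{JK} D. Jerison, N. Kamburov, Free boundaries subject to topological constraints, Discrete Contin. Dyn. Syst. 39 (2019).

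\bibitem{KKMS} M. Karpukhin, R. Kusner, P. McGrath, D. Stern, Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization, arXiv:2402.13121.

\bibitem{KN} D. Kinderlehrer, L. Nirenberg, Regularity in free boundary problems, Ann. Scuola Norm. Sup. Pisa 4 (1977).

\bibitem{PZ} D. Parise, J. J. Zhu, Uniqueness of free boundary minimal annuli, arXiv:2609.17512.

\bibitem{Sch} R. Schneider, Convex bodies: the Brunn--Minkowski theory, 2nd ed., Cambridge University Press, 2014.

\bibitem{Sic} P. Sicbaldi, Extremal domains of big volume for the first eigenvalue of the Laplace--Beltrami operator in a compact manifold, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).

\bibitem{Sm} S. Smale, An infinite dimensional version of Sard's theorem, Amer. J. Math. 87 (1965).

\bibitem{Sou} R. Souam, Schiffer's problem and an isoperimetric inequality for the first buckling eigenvalue of domains on $\mathbb S^2$, Ann. Global Anal. Geom. 27 (2005).

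\bibitem{Sou2} R. Souam, Remarks on the critical catenoid and an overdetermined eigenvalue problem in $\mathbb S^2$, arXiv:2610.06386.

\bibitem{Tr} M. Traizet, Classification of the solutions to an overdetermined elliptic problem in the plane, Geom. Funct. Anal. 24 (2014).

\bibitem{Wh} B. White, The space of minimal submanifolds for varying Riemannian metrics, Indiana Univ. Math. J. 40 (1991).

\end{thebibliography}

\end{document}
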